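\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\oH}{\mathrm{oH}}
\newcommand{\oP}{\mathrm{oP}}
\newcommand{\oDD}{\mathrm{o\Delta}}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rigidity and finiteness of TPMS]{Rigidity and finiteness of embedded\\ triply periodic minimal surfaces}
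\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Triply periodic minimal surfaces}
\subjclass[2020]{Primary 53A10; Secondary 14D07, 32G20}

\begin{abstract}
The period problem for a triply periodic minimal surface (TPMS) with a given
lattice has as many equations as unknowns. Its solutions are therefore expected
to be isolated. This is known for non-degenerate surfaces, but degenerate ones
occur already among the deformations of Schwarz' P and D surfaces. We prove that
every embedded TPMS, of any genus, is isolated in its flat 3-torus up to
translations. Hence a flat 3-torus contains, up to translations, only finitely
many embedded minimal surfaces of given genus and bounded area. It also follows
that the moduli space of embedded TPMS has dimension exactly five in every genus
$g\ge3$, and that only finitely many surfaces of each genus have cubic symmetry.
The main step is valid in flat tori of all dimensions: the flux is constant
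along any family of closed minimal surfaces in a fixed torus.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the dimension of the moduli space of embedded triply
periodic minimal surfaces (TPMS) of arbitrary genus, its singular part included.

The examples of H.\ A.\ Schwarz~\cite{schwarz} come in families, along which
the period lattice changes its shape. In genus three, Meeks~\cite{meeks} found
a family of dimension five. This is the number of parameters of a lattice up to
similarity. Traizet~\cite{traizet} then showed that every flat 3-torus contains
embedded minimal surfaces of every genus $g\ge3$, with arbitrarily large area.
These results suggest that a TPMS is determined by its lattice up to a discrete
choice.

Near a \emph{non-degenerate} surface, that is, one whose periodic Jacobi fields
all come from translations, this follows from the implicit function theorem;
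see Koiso, Piccione and Shoda~\cite{kps}. For immersed surfaces, the generic
deformation theory was developed through period maps by Pirola~\cite{pirola},
Arezzo and Pirola~\cite{ap}, and Ejiri~\cite{ejiri}.

Degenerate surfaces cannot be ignored, however, because it is at them that
different families are attached to each other. Chen and Weber~\cite{cwD,cwH}
constructed two families, $\oDD$ and $\oH$, that branch off the Meeks family,
and the second one leads to Schwarz' H surfaces. At a degenerate surface, the
implicit function theorem does not exclude a continuum of non-congruent
surfaces in one torus, or a piece of the moduli space of dimension larger than
five. We will show that neither exists.

\medskip

Let $T=\R^3/\Lambda$ be a flat 3-torus. By an \emph{embedded TPMS of genus $g$
in $T$} we mean a closed, connected, orientable, non-flat, embedded minimal
surface of genus $g$ in $T$. We use the same name for its preimage in $\R^3$.
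Our main result is the following.

\begin{theorem}\label{thm:main}
	Let $T$ be any flat 3-torus. For every $g$ and every $A>0$, there are, up to
	translations, only finitely many embedded TPMS in $T$ of genus $g$ and area
	at most $A$. Moreover, the members of a smooth 1-parameter family of embedded
	TPMS in $T$ are translates of each other.
\end{theorem}

No symmetry, non-degeneracy or genericity is assumed. By Traizet's theorem, the
area bound is necessary for every $T$ and every $g\ge3$. So each flat 3-torus
contains a countable infinity of embedded TPMS of each genus $g\ge3$, up to
translations.

\begin{corollary}\label{cor:dim}
	For every $g\ge3$, the moduli space of embedded TPMS of genus $g$ up to
	similarity has dimension exactly five.
\end{corollary}

Many classical examples, such as the P and D surfaces and Schoen's
gyroid~\cite{schoen}, have \emph{cubic symmetry}: no line is preserved by the
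linear parts of all their symmetries. For such surfaces the area bound can be
removed.

\begin{corollary}\label{cor:cubic}
	For every $g$ there are, up to similarity, only finitely many embedded TPMS
	of genus $g$ with cubic symmetry. Here the genus refers to the lattice of all
	translations that preserve the surface and its orientation.
\end{corollary}

\medskip

Let us explain the ideas behind Theorem~\ref{thm:main}.

A model for the problem appears in the limit where a surface of genus three
looks like parallel planes joined by small catenoids. In the case considered
in~\cite{cwH}, the position of a neck must be a critical point of the Green
function of a flat 2-torus. This condition is real analytic but not
holomorphic, and it is a theorem of Lin and Wang~\cite{linwang} that it has at
most five solutions. The period problem is a system of the same kind with
$6g-6$ real unknowns. No general principle forces its solutions to be isolated.
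Indeed, the count of equations is the same in flat 4-tori, where holomorphic
curves move in families of arbitrarily large dimension.

Along a family of holomorphic curves, the \emph{flux}, i.e.\ the integral of the
conormal along each closed curve, does not change. Our first step shows that
this is true of all families.

\begin{theorem}\label{thm:fluxintro}
	Along a smooth 1-parameter family of conformal branched minimal immersions of
	a closed oriented surface of genus $g\ge2$ into a fixed flat torus of any
	dimension, the flux is constant.
\end{theorem}

To see why this might hold, suppose that the family survives some perturbation
of the periods. The area is constant along each perturbed family, so its first
variation is the same for all members. This first variation is the pairing of
the flux with the perturbation. A merely analytic family has no reason to
survive. But Weierstrass data are algebraic while their periods are
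transcendental, and this forces a complexification of the family to survive all
perturbations that come from a certain monodromy group. Hodge theory provides
one such perturbation for which the derivative of the pairing is the squared
norm of the derivative of the flux.

The second step uses embeddedness. An embedded TPMS divides the torus into two
labyrinths. By extending spinors from the surface into both of them, we show
that the spin bundle has no holomorphic sections besides those of the
Weierstrass representation. This rules out deformations with constant flux.

\medskip

The sections are arranged as follows.

In Section~\ref{sec:period}, we describe the minimal surfaces with prescribed
periods as a real analytic subset of Teichm\"uller space.

Section~\ref{sec:flux} contains the proof of Theorem~\ref{thm:fluxintro}. As a
by-product, this subset turns out to be complex analytic.

In Section~\ref{sec:spinor}, we study spinors on an embedded TPMS and obtain a
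spanning set for its holomorphic quadratic differentials.

The two steps are combined in Section~\ref{sec:rigid} to prove
Theorem~\ref{thm:main}. The corollaries are derived in Section~\ref{sec:moduli}.

\medskip

Both steps borrow tools from other subjects. The transcendence argument in the
proof of Proposition~\ref{prop:direction} is the one by which Bl\'azquez-Sanz,
Casale, Freitag and Nagloo~\cite{bcfn} prove their Ax--Schanuel theorem; see
also~\cite{ax,bt}. We reproduce the part that we need. The use of the theorem
of the fixed part in that proof is standard, compare Andr\'e~\cite{andre}. The
symplectic view of the periods of minimal surfaces in tori is due to
Ejiri~\cite{ejiri}. The integral identity in Section~\ref{sec:spinor} is the
flat case of the spinorial Reilly formula, which Hijazi, Montiel and
Zhang~\cite{hmz} applied to the Dirac operator of embedded hypersurfaces, and
Proposition~\ref{prop:spinors} is close to the equality case of their estimate.

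\section{Weierstrass Data with Prescribed Periods}
\label{sec:period}

Fix a closed oriented surface $\Sigma$ of genus $g\ge2$, and let $\cT$ be its
Teichm\"uller space. The space $V=H^1(\Sigma;\C)$ carries the symplectic form
$\omega(a,b)=\int_\Sigma a\wedge b$. For $x\in\cT$, we denote by $\Sigma_x$ the
corresponding Riemann surface, and by $F_x\subset V$ the space of classes of
its holomorphic 1-forms. Then $V=F_x\oplus\overline{F_x}$. The \emph{Weil
operator} $J_x$ acts by $i$ on $F_x$ and by $-i$ on $\overline{F_x}$. It is
real, preserves $\omega$, and depends real analytically on $x$. For a real class
$v=[\eta+\bar\eta]\ne0$ with $\eta$ holomorphic, we have
\begin{equation}\label{eq:positive}
	-\omega(v,J_xv)=2i\int_\Sigma\eta\wedge\bar\eta>0 .
\end{equation}

Now fix real classes $\lambda=(\lambda_1,\dots,\lambda_n)\in H^1(\Sigma;\R^n)$.
For each $x$, there are unique holomorphic 1-forms $\Phi=(\phi_1,\dots,\phi_n)$
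on $\Sigma_x$ with $[\phi_k+\bar\phi_k]=\lambda_k$. If the periods of $\lambda$
belong to a lattice $\Lambda\subset\R^n$, then
\begin{equation}\label{eq:weierstrass}
	X_x=\int(\Phi+\bar\Phi)\colon\Sigma_x\to\R^n/\Lambda
\end{equation}
is, up to translation, the only harmonic map on $\Sigma_x$ whose differential
has the class $\lambda$. In a smooth local trivialization of the universal
curve, it depends smoothly on $x$. It is weakly conformal if and only if $x$
belongs to
\[
	\cZ_\lambda:=\{x\in\cT : \phi_1^2+\dots+\phi_n^2=0\}.
\]
Thus $\cZ_\lambda$ parametrizes the branched minimal surfaces with periods
$\lambda$, up to translation. It is the zero set of a real analytic section of
the bundle of holomorphic quadratic differentials. The \emph{flux} of
$x\in\cZ_\lambda$ is the class
\begin{equation}\label{eq:flux}
	2\im[\Phi]=-J_x\lambda\in H^1(\Sigma;\R^n).
\end{equation}
So the flux is constant if and only if the classes $[\phi_k]\in V$ are constant.

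We will reduce questions about $\cZ_\lambda$ to paths by the \emph{curve
selection lemma}~\cite{loj}: if $x_0$ lies in the closure of a semianalytic set
$Y$, there is a real analytic path $x(t)$, $|t|<\epsilon$, with $x(0)=x_0$ and
$x(t)\in Y$ for $t>0$.

The velocity of a path in $\cT$ is represented by a Beltrami differential
$\mu$. It is zero if and only if the pairing
\[
	\langle\mu,q\rangle=\int_\Sigma\mu(z)\,q(z)\,d^2z
\]
vanishes for all $q$ in the $(3g-3)$-dimensional space of holomorphic quadratic
differentials. Here $d^2z$ is the Lebesgue measure in a conformal coordinate.
If $\phi(t)$ is a smooth family of holomorphic 1-forms along the path, the
$(0,1)$-part of $\dot\phi$ is $\mu\phi$. This gives Rauch's formula
\begin{equation}\label{eq:rauch}
	\omega\Big(\frac{d}{dt}[\phi],[\eta]\Big)=2i\,\langle\mu,\phi\eta\rangle
\end{equation}
for every holomorphic 1-form $\eta$.

Finally, we record a well-known consequence of embeddedness;
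see~\cite{meeks}.

\begin{proposition}\label{prop:sides}
	An embedded TPMS divides $T$ into two connected domains $T_+$ and $T_-$.
\end{proposition}

\begin{proof}
	By the strong halfspace theorem~\cite{hm}, two disjoint properly immersed
	minimal surfaces in $\R^3$ are planes. So the preimage of a closed, connected,
	non-flat, embedded minimal surface in $T$ is connected, and divides $\R^3$
	into two domains. If the surface is orientable, every translation in $\Lambda$
	preserves the normal vector, hence each of the two domains.
\end{proof}

\begin{remark}
	If the surface is non-orientable, the two domains are still preserved by
	$2\Lambda$. Passing to $\R^3/2\Lambda$, we see that Theorem~\ref{thm:main}
	extends to non-orientable surfaces of given Euler characteristic.
\end{remark}

\section{Constancy of the Flux}
\label{sec:flux}

In this section, $n$ and $\lambda$ are arbitrary, and neither embeddedness nor
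the lattice plays a role. We prove Theorem~\ref{thm:fluxintro} in the following
stronger form.

\begin{theorem}\label{thm:flux}
	The flux is locally constant on $\cZ_\lambda$, and $\cZ_\lambda$ is a complex
	analytic subset of $\cT$.
\end{theorem}

The essential case is that of a path.

\begin{proposition}\label{prop:path}
	The flux is constant along every real analytic path $x(t)$ in $\cZ_\lambda$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:flux}]
	Let $x_0\in\cZ_\lambda$. The points of $\cZ_\lambda$ whose flux differs from
	that of $x_0$ form a semianalytic set. By curve selection and
	Proposition~\ref{prop:path}, $x_0$ is not in its closure.

	Let $a_k\in V$ be the class of $\phi_k$ at $x_0$. We have just shown that a
	point $x$ near $x_0$ lies in $\cZ_\lambda$ if and only if all $a_k$ belong to
	$F_x$ and the squares of their holomorphic representatives sum to zero. These
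	conditions are holomorphic in $x$.
\end{proof}

For the rest of the section, we fix a real analytic path $x(t)$ in
$\cZ_\lambda$, defined on an open interval, and write $J=J(t)$ for its Weil
operator. We begin by lifting the path to an algebraic variety on which
$\Sigma_x$ and its complex conjugate vary independently.

\medskip

Let $\cR$ be the moduli space of smooth complex curves $C$ of genus $g$ together
with a basis of $H^1(C;\Z/3)$. It is smooth and quasi-projective, and carries a
universal curve. Through algebraic de Rham cohomology, the spaces $H^1(C;\C)$
form an algebraic vector bundle over $\cR$. The intersection form, the subbundle
$H^{1,0}(C)$ and the multiplication of holomorphic 1-forms are algebraic. So is
the flat Gauss--Manin connection $\nabla$, whose parallel sections are the
locally constant cohomology classes~\cite{katzoda}.

Let $P$ be the set of tuples $(C_1,C_2,m_1,m_2)$ such that
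\begin{itemize}
	\item $C_1$ and $C_2$ are points of $\cR$;
	\item $m_j\colon H^1(C_j;\C)\to V$ is a linear isomorphism that takes the
		intersection form of $C_j$ to $\omega$ for $j=1$, and to $-\omega$ for $j=2$;
	\item the subspaces $F_j=m_j(H^{1,0}(C_j))$ satisfy $V=F_1\oplus F_2$.
\end{itemize}
This is a smooth quasi-projective variety. It carries the algebraic 1-form
\[
	\Omega=(\Omega_1,\Omega_2),\qquad \Omega_j=(\nabla m_j)\,m_j^{-1},
\]
with values in the Lie algebra
$\fs=\mathfrak{sp}(V)\oplus\mathfrak{sp}(V)$. For a local section $s$ of
$H^1(C_j;\C)$ over $P$, we have
\begin{equation}\label{eq:leibniz}
	d(m_js)=\Omega_j\,m_js+m_j\nabla s .
\end{equation}
In a local parallel frame, $\Omega_j=dm_j\,m_j^{-1}$. Hence
\begin{equation}\label{eq:mc}
	d\Omega(v,w)=[\Omega(v),\Omega(w)] .
\end{equation}

Fix a basis of $H^1(\Sigma;\Z/3)$, and let $\overline{\Sigma_x}$ be the Riemann
surface with the conjugate complex structure. Then
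\[
	p(t)=\big(\Sigma_{x(t)},\overline{\Sigma_{x(t)}},\mathrm{id},\mathrm{id}\big)
\]
is a real analytic path in $P$. Along it, $F_1=F_{x(t)}$,
$F_2=\overline{F_{x(t)}}$, and
\begin{equation}\label{eq:horizontal}
	\Omega(\dot p)=0 .
\end{equation}

Let $W$ be the smallest closed complex algebraic subset of $P$ that contains the
path. By analyticity, a closed algebraic subset either contains the whole path
or meets it for a discrete set of $t$. Therefore $W$ is irreducible, and the
image of every open subinterval is Zariski dense in $W$. Let $W_0$ be the set of
smooth points of $W$ at which the restriction of $\Omega$ to the tangent space
has maximal rank. It is Zariski open and dense in $W$, hence connected.

It suffices to prove Proposition~\ref{prop:path} on a subinterval, so we may
assume that the path lies in $W_0$. The key point is that $W_0$ has enough
tangent vectors.

\begin{proposition}\label{prop:direction}
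	Fix $t_0$, and put $\xi=J(t_0)^{-1}\dot J(t_0)\in\mathfrak{sp}(V)$. There is a
	vector $w$ tangent to $W_0$ at $p(t_0)$ such that $\Omega(w)=(\xi,\xi)$.
\end{proposition}

We first show how this is used.

\begin{proof}[Proof of Proposition~\ref{prop:path}]
	At each point of $P$, decompose $\lambda_k=\alpha_k+\beta_k$ with
	$\alpha_k\in F_1$ and $\beta_k\in F_2$. Then $\phi_k=m_1^{-1}\alpha_k$ and
	$\psi_k=m_2^{-1}\beta_k$ are holomorphic 1-forms on $C_1$ and $C_2$,
	respectively, and depend algebraically on the point. Along the path, the
	$\phi_k$ are the Weierstrass data and $\psi_k=\bar\phi_k$. So the algebraic
	equations
	\begin{equation}\label{eq:null}
		\sum_k\phi_k^2=0\qquad\text{and}\qquad\sum_k\psi_k^2=0
	\end{equation}
	hold on the path, and hence on all of $W$.

	Consider the function $E=\sum_k\omega(\alpha_k,\beta_k)$. On the path, $iE$ is
	the area. Since $d\alpha_k=-d\beta_k$, we have
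	\[
		dE=\sum_k\big(\omega(d\alpha_k,\alpha_k)-\omega(d\beta_k,\beta_k)\big).
	\]
	We expand $d\alpha_k$ and $d\beta_k$ by~\eqref{eq:leibniz}. According
	to~\eqref{eq:rauch}, the terms that involve $\nabla$ add up to pairings of
	Beltrami differentials with $\sum\phi_k^2$ and $\sum\psi_k^2$. They vanish on
	$W_0$ by~\eqref{eq:null}. What remains is
	\begin{equation}\label{eq:dE}
		dE=M(\Omega)\qquad\text{on }W_0,
	\end{equation}
	where $M$ assigns to each point of $P$ the linear form
	\[
		M(\xi_1,\xi_2)=\sum_k\big(\omega(\xi_1\alpha_k,\alpha_k)
		-\omega(\xi_2\beta_k,\beta_k)\big)
	\]
	on $\fs$. Take the exterior derivative of~\eqref{eq:dE}. By~\eqref{eq:mc}, we
	obtain
	\[
		0=(\partial_vM)(\Omega(w))-(\partial_wM)(\Omega(v))
		+M([\Omega(v),\Omega(w)])
	\]
	for any two tangent vectors $v,w$ at a point of $W_0$. We choose
	$v=\dot p(t_0)$ and the vector $w$ of Proposition~\ref{prop:direction}. The
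	last two terms vanish by~\eqref{eq:horizontal}. So, with $\xi$ held fixed, the
	derivative of $M(\xi,\xi)$ along the path is zero at $t_0$.

	The bilinear form $\omega(\xi a,b)$ is symmetric because
	$\xi\in\mathfrak{sp}(V)$. On the path we have
	$\alpha_k-\beta_k=-iJ\lambda_k$, hence
	\[
		M(\xi,\xi)=\sum_k\omega\big(\xi(\alpha_k+\beta_k),\alpha_k-\beta_k\big)
		=-i\sum_k\omega(\xi\lambda_k,J(t)\lambda_k).
	\]
	Differentiating at $t_0$, where $\dot J=J\xi$, we find
	\[
		\sum_k\omega(\xi\lambda_k,J\xi\lambda_k)=0 .
	\]
	The classes $\xi\lambda_k$ are real, so they all vanish
	by~\eqref{eq:positive}. Thus $\dot J(t_0)\lambda=0$. As $t_0$ was arbitrary,
	the flux~\eqref{eq:flux} is constant.
\end{proof}

The proof of Proposition~\ref{prop:direction} relies on four standard results.
For the first two, consider a smooth projective family over a smooth connected
quasi-projective variety. Let $\mathbb V$ be the local system of first
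cohomology groups of the fibers, and $G$ the Zariski closure of its monodromy
group.
\begin{enumerate}
	\item[(a)] The identity component of $G$ is
		semisimple~\cite[Corollaire~4.2.9]{hodge2}.
	\item[(b)] The Hodge components of a global parallel section of
		$\mathbb V^{\otimes r}\otimes(\mathbb V^*)^{\otimes s}$ are parallel. This is
		the theorem of the fixed part; see~\cite[\S4.1]{hodge2}
		or~\cite[Theorem~7.22]{schmid}.
	\item[(c)] A reductive subgroup of a general linear group consists of all
		elements that fix each of its invariant
		tensors~\cite[Proposition~3.1]{deligne82}.
	\item[(d)] Let $H$ be a connected, not necessarily closed, complex Lie
		subgroup of a general linear group. If $\fh$ and $\hat\fh$ are the Lie
		algebras of $H$ and of its Zariski closure, then
		$[\hat\fh,\hat\fh]=[\fh,\fh]$; see~\cite[Corollary~7.9]{borel}.
\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:direction}]
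	We first show that the subspace $\fh_p=\Omega(T_pW_0)$ of $\fs$ does not depend
	on $p\in W_0$. Since $\Omega$ has constant rank on $W_0$, its kernel is a
	subbundle, and $p\mapsto\fh_p$ is an algebraic map to a Grassmannian. Let $Y$
	and $Z$ be local vector fields on $W_0$ with $\Omega(Z)=0$. Then
	$d\Omega(Z,Y)=0$ by~\eqref{eq:mc}, that is,
	\[
		\partial_Z\big(\Omega(Y)\big)=\Omega([Z,Y]).
	\]
	The right side belongs to $\fh_p$ at every point $p$. So the differential of
	$p\mapsto\fh_p$ vanishes on the kernel of $\Omega$.
	By~\eqref{eq:horizontal}, this map is constant along the path. The path is
	Zariski dense, hence the map is constant on $W_0$. We call its value $\fh$.
	Since $\Omega$ takes values in $\fh$ on $W_0$, so does $d\Omega$,
	and~\eqref{eq:mc} shows that $\fh$ is a Lie subalgebra.

	Next we compare $\fh$ with the monodromy of the family $C_1\times C_2$ over
	$W_0$. Its local system $\mathbb V=H^1(C_1;\C)\oplus H^1(C_2;\C)$ is
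	identified, as a vector bundle, with $V\oplus V$ by $(m_1,m_2)$.
	By~\eqref{eq:leibniz}, the parallel transport $U$ along a curve $\gamma$ in
	$W_0$ solves $\dot U=\Omega(\dot\gamma)U$. It therefore belongs to the
	connected Lie subgroup $H$ with Lie algebra $\fh$. Let $G$ be the Zariski
	closure of the monodromy group based at $p(t_0)$, and $\fg$ its Lie algebra.
	Then $G$ lies in the Zariski closure of $H$, and (a) and (d) give
	\begin{equation}\label{eq:inclusion}
		\fg=[\fg,\fg]\subset[\hat\fh,\hat\fh]\subset\fh .
	\end{equation}

	It remains to show that $(\xi,\xi)\in\fg$. Along the path, parallel transport
	is the identity of $V\oplus V$ by~\eqref{eq:horizontal}, and the Weil operator
	of $\mathbb V$ is $\mathbb J(t)=(J(t),-J(t))$. Let $\tau$ be a tensor fixed by
	$G$. It extends to a global parallel section over $W_0$. By (b), its Hodge
	components $\tau^{a,b}$ at $p(t)$ do not depend on $t$. Then neither does
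	\[
		\mathbb J(t)\,\tau=\sum_{a,b}i^{a-b}\tau^{a,b}.
	\]
	So $\mathbb J(t_0)^{-1}\mathbb J(t)$ fixes every invariant tensor of $G$. By
	(a) and (c), it belongs to $G$. Its derivative at $t_0$ is $(\xi,\xi)$, which
	therefore lies in $\fg$, and in $\fh$ by~\eqref{eq:inclusion}.
\end{proof}

\begin{remark}
	The set $\cZ_\lambda$ can have positive dimension even for $n=3$. For an
	example, compose a TPMS with a branched covering and move the branch points.
	So a further argument is needed to obtain Theorem~\ref{thm:main}.
\end{remark}

\section{Spinors on Embedded Surfaces}
\label{sec:spinor}

Throughout this section, $X\colon\Sigma\to T$ is an embedded TPMS of genus $g$,
with Weierstrass data $\Phi=X_z\,dz$, unit normal $N$ and Gauss curvature $K$.
Its Hopf differential $Q=(X_{zz}\cdot N)\,dz^2$ is holomorphic. Let
\[
	\mathcal U=\{\phi_1\eta_1+\phi_2\eta_2+\phi_3\eta_3 :
	\eta_1,\eta_2,\eta_3\text{ holomorphic 1-forms}\}.
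\]

\begin{theorem}\label{thm:span}
	The space of holomorphic quadratic differentials on an embedded TPMS is
	$\mathcal U\oplus\C Q$.
\end{theorem}

The relations among the products $\phi_k\eta_k$ are governed by spinors. Let
$\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices, and write
$\sigma(v)=\sum v_k\sigma_k$ for $v\in\C^3$. The $\sigma_k$ are Hermitian and
traceless, and
\begin{equation}\label{eq:pauli}
	\sigma(v)\sigma(w)=(v\cdot w)\,I+i\,\sigma(v\times w),
\end{equation}
where both products are complex bilinear. Consider the space
\[
	\cS=\{\psi\in C^\infty(\Sigma,\C^2) : \sigma(dX)\wedge d\psi=0\}.
\]
Embeddedness enters the proof of Theorem~\ref{thm:span} only through the next
proposition.

\begin{proposition}\label{prop:spinors}
	The complex dimension of $\cS$ is at most four.
\end{proposition}

\begin{proof}
	The space $\cS$ does not depend on the orientation, so we may orient $\Sigma$
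	as the boundary of the domain $T_+$ of Proposition~\ref{prop:sides}, with
	outer normal $N$. For $\C^2$-valued functions on $\Sigma$, put
	\[
		B(\psi,\chi)=\int_\Sigma\psi^*\sigma(dX)\wedge d\chi ,
	\]
	where $\psi^*$ is the conjugate transpose. By Stokes' theorem,
	\[
		B(\psi,\chi)+\overline{B(\chi,\psi)}
		=\sum_k\int_\Sigma dX_k\wedge d(\psi^*\sigma_k\chi)=0 .
	\]
	If $\psi\in\cS$, then $B(\chi,\psi)=0$, and so $B(\psi,\chi)=0$, for all
	$\chi$. Consequently,
	\begin{equation}\label{eq:B}
		B(\chi-\psi,\chi-\psi)=B(\chi,\chi).
	\end{equation}

	Let $D=\sum\sigma_k\partial_k$ be the Dirac operator on $\C^2$-valued
	functions on $T$. For a smooth function $\Psi$, the relation~\eqref{eq:pauli}
	gives
	\[
		\big(|\nabla\Psi|^2-|D\Psi|^2\big)\,dx_1\wedge dx_2\wedge dx_3
		=i\,d\big(\Psi^*\sigma(dx)\wedge d\Psi\big),
	\]
	where $\nabla$ now denotes the ordinary gradient. Hence
	\begin{equation}\label{eq:reilly}
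		\int_{T_\pm}\big(|\nabla\Psi|^2-|D\Psi|^2\big)=\pm\,i\,B(\Psi,\Psi).
	\end{equation}
	Take $\psi\in\cS$ and extend it to a smooth function on $T$, again called
	$\psi$. From~\eqref{eq:B} and~\eqref{eq:reilly} we obtain
	\begin{equation}\label{eq:twosides}
		\int_{T_+}|\nabla(\chi-\psi)|^2+\int_{T_-}|\nabla\chi|^2
		=\int_{T_+}|D(\chi-\psi)|^2+\int_{T_-}|D\chi|^2
	\end{equation}
	for all smooth $\chi\colon T\to\C^2$. By density, this holds for all $\chi$ in
	the Sobolev space $W^{1,2}(T,\C^2)$.

	Now suppose that
	\begin{equation}\label{eq:mean}
		\int_\Sigma\sigma(N)\psi\,dA=0 .
	\end{equation}
	Let $f$ be equal to $D\psi$ on $T_+$ and to $0$ on $T_-$. By the divergence
	theorem, $f$ has mean zero. On the Fourier mode with frequency $k\ne0$, the
	operator $D$ acts by $2\pi i\,\sigma(k)$, which is $2\pi|k|$ times a unitary
	matrix. So there is $\chi\in W^{1,2}(T,\C^2)$ with $D\chi=f$.

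	For this $\chi$, the right side of~\eqref{eq:twosides} is zero. Thus
	$\chi-\psi$ is constant on $T_+$, and $\chi$ is constant on $T_-$. The traces
	of $\chi$ on $\Sigma$ from the two sides agree, so $\psi$ is constant on
	$\Sigma$.

	We have shown that~\eqref{eq:mean}, which consists of two linear conditions,
	cuts $\cS$ down to a space of dimension at most two.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
	Since $X$ is a conformal immersion, the matrix $\sigma(X_z)$ is non-zero and
	has square zero. Its kernel and its image coincide, and form a holomorphic
	line subbundle $\ell\subset\Sigma\times\C^2$. Let $\cH$ be the space of
	holomorphic 1-forms with values in $\ell$.

	We claim that $\dim\cH\le2$. The matrix $\sigma(X_z)$ maps the Hermitian
	complement $\ell^\perp$ isomorphically onto $\ell$, while its adjoint
	$\sigma(X_{\bar z})$ vanishes on $\ell^\perp$. So each $\zeta\in\cH$ can be
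	written as $\zeta=\sigma(dX)\psi$ with a unique smooth section $\psi$ of
	$\ell^\perp$. As $\zeta$ is closed, $\psi\in\cS$. The antilinear map
	$\psi\mapsto\sigma_2\bar\psi$ anticommutes with every $\sigma_k$, hence
	preserves $\cS$. It sends each vector to an orthogonal one, hence sections of
	$\ell^\perp$ to sections of $\ell$. Therefore $2\dim\cH\le\dim\cS$, and the
	claim follows from Proposition~\ref{prop:spinors}.

	Next, let $\eta=(\eta_1,\eta_2,\eta_3)$ be holomorphic 1-forms with
	$\Phi\cdot\eta=0$. By~\eqref{eq:pauli}, $\sigma(\eta)$ anticommutes with
	$\sigma(\Phi)$, so it preserves $\ell$. It acts on $\ell$ as multiplication by
	a holomorphic 1-form $e$ and, being traceless, on $\C^2/\ell$ as
	multiplication by $-e$. Thus both columns of the matrix $\sigma(\eta)+eI$
	belong to $\cH$. This matrix depends linearly on $\eta$, and its traceless
	part determines $\eta$. So the solutions of $\Phi\cdot\eta=0$ form a space of
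	dimension at most four, and
	\[
		\dim\mathcal U\ge3g-4 .
	\]

	It remains to see that $Q\notin\mathcal U$. The Weingarten equation of a
	minimal surface reads
	\begin{equation}\label{eq:weingarten}
		N_{\bar z}=\nu X_z,\qquad\text{where}\quad
		\nu=-\frac{\overline{Q(z)}}{|X_z|^2}.
	\end{equation}
	Here $\nu$ is a Beltrami differential. Since $K=-|\nu|^2$ and
	$dA=2|X_z|^2d^2z$, we have
	\begin{equation}\label{eq:nuQ}
		\nu(z)\,Q(z)\,d^2z=\tfrac12K\,dA .
	\end{equation}
	For a holomorphic 1-form $\eta$, Stokes' theorem gives
	\[
		\langle\nu,\phi_k\eta\rangle=\int_\Sigma(N_k)_{\bar z}\,\eta(z)\,d^2z=0 .
	\]
	So $\nu$ annihilates $\mathcal U$, whereas
	$\langle\nu,Q\rangle=2\pi(1-g)\ne0$ by~\eqref{eq:nuQ} and Gauss--Bonnet.
\end{proof}

\begin{remark}\label{rem:spin}
	The space $\cH$ is the space of holomorphic sections of the spin bundle in the
	spinor representation of the surface~\cite{ks}. This bundle has degree $g-1$.
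	For $g\le4$, Clifford's theorem gives $\dim\cH\le2$, so that
	Theorem~\ref{thm:span} also holds for immersed surfaces. In higher genus there
	are immersed TPMS with $\dim\cH\ge3$; see~\cite{bp}.
\end{remark}

\section{Non-Existence of Non-Trivial Deformations}
\label{sec:rigid}

We can now show that embedded surfaces are isolated. In this section $n=3$, and
the periods of $\lambda$ lie in the lattice of $T$.

\begin{theorem}\label{thm:isolated}
	If $x_0\in\cZ_\lambda$ and $X_{x_0}\colon\Sigma\to T$ is an embedding, then
	$x_0$ is an isolated point of $\cZ_\lambda$.
\end{theorem}

\begin{proof}
	Otherwise, curve selection gives a non-constant real analytic path $x(t)$ in
	$\cZ_\lambda$ through $x_0$. After shortening the path, all $X_{x(t)}$ are
	embeddings. We will show that $\dot x(t_0)=0$ for every $t_0$, which is a
	contradiction.

	For $t$ near $t_0$, reparametrize the surfaces by an isotopy as normal graphs
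	over $X=X_{x(t_0)}$. This does not change the path in $\cT$. The variation
	field is then $uN$, where $u$ solves the Jacobi equation $\Delta u=2Ku$.
	By~\eqref{eq:weingarten}, the coefficient $X_{\bar z}\cdot X_{\bar z}$ of
	$d\bar z^2$ in the induced metric has the derivative
	\[
		2\,X_{\bar z}\cdot(uN)_{\bar z}=2u\nu\,|X_z|^2 .
	\]
	The metric at $t_0$ is $2|X_z|^2|dz|^2$. So $\dot x(t_0)$ is represented by
	the Beltrami differential $\mu=u\nu$.

	By Proposition~\ref{prop:path}, the classes $[\phi_k]$ are constant along the
	path. Hence $\mu$ annihilates $\mathcal U$ by~\eqref{eq:rauch}. It also
	annihilates the Hopf differential, because~\eqref{eq:nuQ} gives
	\[
		\langle\mu,Q\rangle=\frac12\int_\Sigma uK\,dA
		=\frac14\int_\Sigma\Delta u\,dA=0 .
	\]
	By Theorem~\ref{thm:span}, $\mu$ annihilates all holomorphic quadratic
	differentials. Thus $\dot x(t_0)=0$.
\end{proof}

To pass from isolation to finiteness, we need a compactness statement. It is
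standard, but we include the argument.

\begin{proposition}\label{prop:compact}
	Let $\Sigma_j$ be embedded TPMS in $T$ of genus $g$ and bounded area. Then a
	subsequence converges smoothly, with multiplicity one, to an embedded TPMS of
	genus $g$.
\end{proposition}

\begin{proof}
	We use the compactness theorem for closed embedded minimal surfaces of bounded
	genus and area in a closed 3-manifold~\cite{cs,anderson,white}. It provides a
	subsequence that converges in the Hausdorff sense to a smooth closed embedded
	minimal surface $\Sigma_\infty$. The convergence is smooth, with finite
	multiplicity, away from a finite set. It is smooth everywhere if the
	multiplicity is one. As the $\Sigma_j$ are connected, so is $\Sigma_\infty$.

	Suppose that $\Sigma_\infty$ is a flat 2-torus. For large $j$, the signed
	distance to it is a well-defined harmonic function on $\Sigma_j$, hence
	constant. Then $\Sigma_j$ is flat, which we have excluded.

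	Suppose that the multiplicity is at least two. Over the punctured surface
	$\Sigma_\infty$, or its two-sided double cover, consider the distance between
	the highest and the lowest sheet of $\Sigma_j$, normalized to be $1$ at a
	fixed point. By Harnack's inequality, a subsequence converges to a positive
	solution of $\Delta u=2Ku\le0$. A positive superharmonic function on a closed
	surface with finitely many punctures is constant. So $K=0$, and
	$\Sigma_\infty$ is flat after all.

	Hence the multiplicity is one, and $\Sigma_\infty$ is diffeomorphic to
	$\Sigma_j$ for large $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
	Let $X\colon\Sigma\to T$ be an embedded TPMS, with conformal structure $x_0$
	and periods $\lambda=[dX]$. A minimal surface that is smoothly close to it is
	a normal graph. Its parametrization as a graph is homotopic to $X$, so it
	defines a point of $\cZ_\lambda$ close to $x_0$. By
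	Theorem~\ref{thm:isolated}, this point is $x_0$. By the uniqueness of the
	harmonic map~\eqref{eq:weierstrass}, the surface is a translate of
	$X(\Sigma)$.

	This proves the statement about families. It also shows that a sequence of
	embedded TPMS, no two of which are translates, has no subsequence that
	converges as in Proposition~\ref{prop:compact}. So such a sequence cannot have
	fixed genus and bounded area.
\end{proof}

\begin{remark}
	By Remark~\ref{rem:spin}, Theorem~\ref{thm:isolated} holds for all immersions
	of genus at most four. We do not know whether it holds for immersions of every
	genus. By Theorem~\ref{thm:flux}, a counterexample would have to move in a
	holomorphic family with constant complex periods.
\end{remark}

\section{Revisiting the Moduli Space}
\label{sec:moduli}

We now let the lattice vary. Let $\cL$ be the 5-dimensional manifold of upper
triangular real $3\times3$ matrices with positive diagonal and determinant one.
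Every lattice in $\R^3$ is similar to $L\Z^3$ for some $L\in\cL$. For
$\rho\in H^1(\Sigma;\Z^3)$, put
\[
	\cE_\rho=\{(x,L)\in\cT\times\cL : x\in\cZ_{L\rho}\text{ and }
	X_x\colon\Sigma\to\R^3/L\Z^3\text{ is an embedding}\}.
\]
This is an open subset of a real analytic set. The disjoint union $\cE$ of the
countably many $\cE_\rho$ parametrizes the embedded TPMS of genus $g$ up to
similarity, together with markings of the surface and of the lattice. The
moduli space is the quotient of $\cE$ by the discrete group of changes of
marking. By its dimension we mean that of $\cE$, which is the largest dimension
of a submanifold of $\cT\times\cL$ contained in some $\cE_\rho$.
Corollary~\ref{cor:dim} is part of the following statement.

\begin{theorem}\label{thm:dim}
	For every $g\ge3$, the projection $\cE\to\cL$ has discrete fibers, and
	$\dim\cE=5$.
\end{theorem}

\begin{proof}
	The fibers are discrete by Theorem~\ref{thm:isolated}. Restrict the projection
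	to a submanifold, and consider a point where its rank is maximal. If the
	submanifold had dimension larger than five, the fiber through this point would
	contain a curve, by the constant rank theorem. So $\dim\cE\le5$.

	By~\cite{traizet}, every flat 3-torus contains an embedded TPMS of genus $g$.
	So the projection is surjective. Since $\cE$ is a countable union of
	submanifolds, one of them must have dimension five by Sard's theorem.
\end{proof}

\begin{remark}
	The theorem applies in particular along the curve $\overline\oH\cap\oP$ found
	in~\cite{cwH}: whatever other branches pass through these surfaces, the
	lattice varies along each of them. We do not claim that $\cE$ has dimension
	five at each of its points.
\end{remark}

We turn to surfaces with cubic symmetry. Corollary~\ref{cor:cubic} will follow
from an area bound.

\begin{proposition}\label{prop:area}
	For a fixed flat 3-torus $T$ and a fixed genus $g$, the embedded TPMS with
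	cubic symmetry have bounded area.
\end{proposition}

\begin{proof}
	Suppose that $\Sigma_j$ are such surfaces with areas tending to infinity. By
	Gauss--Bonnet, $\int|K|\,dA=4\pi(g-1)$ on each of them. By the Fiala--Hartman
	inequality (see~\cite{hartman} and~\cite[Chapter~4]{sst}), an intrinsic ball
	of radius $r$ has area at most
	\[
		\Big(\pi+\frac12\int_{\Sigma_j}|K|\,dA\Big)r^2=(2g-1)\pi r^2 .
	\]
	Fix $r$ and take a maximal family of disjoint balls of radius $r$ in
	$\Sigma_j$. The concentric balls of radius $2r$ cover $\Sigma_j$, so their
	number tends to infinity with $j$. By a diagonal argument, we find balls with
	centers $q_j$ and radii $r_j\to\infty$ whose total curvature tends to zero. By
	the curvature estimate for minimal surfaces of small total
	curvature~\cite{cs,anderson}, $K$ tends to zero uniformly on the concentric
	balls of radius $r_j-1$.

	Lift the $q_j$ to a fixed fundamental domain of the lattice. After passing to
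	a subsequence, the preimages $\tilde\Sigma_j\subset\R^3$ contain disks $D_j$
	that converge, smoothly on compact sets, to a plane $\Pi$.

	The linear parts of the symmetries of $\tilde\Sigma_j$ form a cubic
	crystallographic point group. Such a group contains the rotation group of a
	regular tetrahedron, and we may assume that these tetrahedral groups converge.
	Their limit preserves no line. So there are symmetries
	$\gamma_j(y)=R_jy+b_j$ of $\tilde\Sigma_j$ such that $R_j\to R$ and $R\Pi$ is
	not parallel to $\Pi$. Composing with lattice translations and passing to a
	subsequence again, we may assume that the $b_j$ converge.

	Then the disks $\gamma_j(D_j)\subset\tilde\Sigma_j$ converge to a plane that
	crosses $\Pi$. For large $j$, they meet $D_j$ transversally at some point.
	This contradicts the embeddedness of $\tilde\Sigma_j$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cubic}]
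	The lattice of all translations that preserve the surface and its orientation
	is invariant under the linear parts of the symmetries. By the classification
	of Bravais lattices, it is similar to the simple, the face-centered or the
	body-centered cubic lattice. So we only have to consider three tori. In each
	of them the area is bounded by Proposition~\ref{prop:area}, and
	Theorem~\ref{thm:main} leaves finitely many surfaces.
\end{proof}

\end{document}
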